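\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\O{\mathcal O}
\def\M{\mathfrak M}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\rb{\bar\rho}
\def\be{\mathbf e}
\def\bff{\mathbf f}
\def\hZ{\widehat Z}
\def\hL{\widehat L}
\def\hQ{\widehat Q}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

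\begin{document}

\title[Reductions of lattices in semi-stable representations]{On the reductions of lattices in semi-stable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We prove that a generic mod $p$ representation of $\gal(\bar K/K)$, semisimple or not, has a semi-stable lift with given regular Hodge--Tate weights if and only if it has a Kisin module whose elementary divisors are bounded by those weights. The dimension and the size of the weights are arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A principal reason for classifying lattices in semi-stable representations is to learn which mod $p$ representations are their reductions. Let $K/\Q_p$ be a finite extension, $G:=\gal(\bar K/K)$ and $\rb:G\to\GL_n(\bar\F_p)$. For which Hodge--Tate weights does $\rb$ have a semi-stable lift? For $\GL_2(\Q_p)$ the answer is contained in the Breuil--M\'ezard conjecture (\cite{BM}, \cite{KisFM}, \cite{Pas}). In higher dimension there are Park's calculations for the weights $(0,1,2)$ \cite{Park}, and the necessary conditions of Bhatt, Gee and Kisin in the crystalline case \cite{BGK}. The work closest to ours is that of Le, Le Hung, Levin and Morra (\cite{MLM}, \cite{Extr}). Their criteria for the existence of lifts concern generic tame inertial types and weights which are small compared with $p$. Semi-stable representations have trivial inertial type, and we know of no earlier criterion for $n>2$ which covers all regular weights. We give one here for every generic $\rb$.

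To describe it, let $G_\infty\subset G$ be the subgroup fixing a compatible system of $p$-power roots of a uniformizer. Kisin \cite{Kis} showed that a lattice in a semi-stable representation is described, as a $G_\infty$-module, by a $\varphi$-module of finite height. Liu \cite{Liu} recovered the action of $G$ by means of $(\varphi,\hat G)$-modules, with a view to studying reductions, and asked whether Kisin's theorem has a converse. In characteristic $0$ it does, up to a finite extension of $K$ \cite{Gao}. Our main result is a converse modulo $p$ which keeps track of the exact weights: \emph{a generic $\rb$ has a semi-stable lift of regular Hodge type $\lambda$ if and only if $\rb|_{G_\infty}$ has a Kisin module of type at most $\lambda$} (Theorem \ref{main}). Genericity depends only on the semisimplification of $\rb$, and not on $\lambda$. We also prove that the component of the Emerton--Gee stack attached to a sufficiently deep Serre weight lies in the semi-stable locus exactly when that weight occurs in the corresponding representation of $\GL_n(\O_K)$. This is a set-theoretic form of the Breuil--M\'ezard conjecture for those components.

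The Kisin module itself is never lifted. We show that the \'etale $\varphi$-module of $\rb$ carries a norm which determines the action of $G$. The position of a Kisin module relative to this norm produces a Serre weight, together with an irreducible family through $\rb$ whose general member is ordinary of that weight. The general member is lifted by automorphic methods, and then we specialize.

The result is not a complete answer. Generic representations exist only when $p$ is large in terms of $n$ and the ramification index, and we do not control the monodromy operator of the lift. Some hypothesis on $\rb$ is unavoidable, since the criterion is false in general (see Example \ref{example}).

\section{Preliminaries and the Main Result}

\subsection{Kisin modules}
Fix $n\ge2$. Let $k$ be the residue field of $K$, $f=[k:\F_p]$, $e$ the ramification index and $\pi$ a uniformizer. Coefficients lie in a finite field $\F$, which we enlarge freely. Index the embeddings $\sigma_j:k\to\F$ by $J=\Z/f$, so that $\sigma_j^p=\sigma_{j-1}$.

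Put $X=\Z^n$, $W=S_n$ and $\eta=(n-1,\dots,1,0)$. Roots, dominance and the order $\le$ refer to the upper triangular Borel subgroup $B\subset\GL_n$. Its diagonal torus is $T$. We write $u^x$ for the diagonal matrix with entries $u^{x_1},\dots,u^{x_n}$. Conditions on elements of $X^J$ are imposed on each component.

Let $R=\varprojlim\O_{\bar K}/p$. A compatible system of $p$-power roots of $\pi$ gives an element $u\in R$, with stabilizer $G_\infty$. Normalize the valuation of the fraction field $\Fr R$ by $v(u)=1$. The functor
$$D(\rb)=\Hom_{G_\infty}\bigl(\rb,k(\!(u)\!)^{\rm sep}\bigr)$$
is an anti-equivalence from $\F$-representations of $G_\infty$ to \'etale $\varphi$-modules with coefficients in $\F$. Such a module is a sum $D=\bigoplus_jD_j$ of $\F(\!(u)\!)$-vector spaces, and $\varphi:D_{j-1}\to D_j$ is $\F$-linear and semi-linear for $u\mapsto u^p$. Given bases $\be_j$, written as rows, we define $A_j\in\GL_n(\F(\!(u)\!))$ by
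$$\varphi(\be_{j-1})=\be_jA_j .$$
To extend the representation from $G_\infty$ to $G$ is to give a continuous semi-linear action of $G$ on $\Fr R\otimes_{k(\!(u)\!)}D$ which commutes with $\varphi$ and $\F$, and for which $G_\infty$ fixes $D$. We call this a \emph{$G$-structure} on $D$.

A \emph{Hodge type} is a collection $\lambda$ of dominant $\lambda_\tau\in X$, indexed by the embeddings $\tau:K\to\bar\Q_p$. It is \emph{regular} if every $\lambda_\tau-\eta$ is dominant. The cyclotomic character has Hodge--Tate weight $1$. Let $\lambda_j$ be the sum of the $e$ vectors $\lambda_\tau$ with $\tau$ above $\sigma_j$.

\begin{definition}
A \emph{Kisin module of type $\le\lambda$} for $\rb$ is a collection of $\F[\![u]\!]$-lattices $\M_j\subset D(\rb)_j$ such that, in bases of these lattices,
$$A_j\in\GL_n(\F[\![u]\!])\,u^{\nu_j}\GL_n(\F[\![u]\!])$$
with $\nu_j$ dominant and $\nu_j\le\lambda_j$.\footnote{After a cyclotomic twist the entries of $\lambda$ are non-negative, and then $\bigoplus\M_j$ is $\varphi$-stable. These modules are the points of a Kisin variety in the sense of \cite{PR}.}
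\end{definition}

\begin{prop}[\cite{Kis}]\label{necessary}
If $\rb$ has a semi-stable lift of Hodge type $\lambda$, then it has a Kisin module of type $\le\lambda$.
\end{prop}

\begin{proof}
We may assume that the entries of $\lambda$ are non-negative. Let $\O$ be a sufficiently large ring of coefficients for the lift. The $j$-th Frobenius matrix of its Kisin module has entries in $\O[\![u]\!]$. Its elementary divisors at $u=\tau(\pi)$, for $\tau$ above $\sigma_j$, are given by $\lambda_\tau$ (\cite{Kis}, \S1.2). Hence each $r\times r$ minor is divisible by $\prod_\tau(u-\tau(\pi))^{\lambda_{\tau,n-r+1}+\dots+\lambda_{\tau,n}}$, with unit quotient when $r=n$. Now reduce modulo the maximal ideal of $\O$.
\end{proof}

\subsection{Generic representations and Serre weights}
A vector $x\in\R^n$ is \emph{$d$-deep} if $\langle x,\alpha\rangle$ has distance at least $d$ from $p\Z$ for every root $\alpha$.

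\begin{definition}
Let $\chi_1,\dots,\chi_n$ be the characters of inertia in $\rb^{\rm ss}$. Choose a multiple $m$ of $f$ such that their orders divide $p^m-1$. We say that $\rb$ is \emph{$d$-generic} if, whenever $r\neq s$ and $\chi_r/\chi_s=\omega_m^c$ for a fundamental character $\omega_m$ of level $m$, the number $c/(p^m-1)$ has distance at least $d/p$ from $\Z$.
\end{definition}

Embed $\GL_n(k)$ in $\GL_n^J$ by the $\sigma_j$. For dominant $\kappa\in X^J$ let $L(\kappa)$ be the simple $\GL_n^J$-module of highest weight $\kappa$. Call $\kappa$ \emph{restricted} if $0\le\langle\kappa_j,\alpha\rangle<p$ for all simple $\alpha$. The restriction of $L(\kappa)$ to $\GL_n(k)$ is then irreducible; it is the \emph{Serre weight} $F(\kappa)$.

For a regular Hodge type $\lambda$, let $V_\lambda$ be the tensor product over $\tau$ of the algebraic representations of $\GL_n(\O_K)$ of highest weights $\lambda_\tau-\eta$. Let $\overline V_\lambda$ be its semisimplified reduction, and put
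$$\JH(\lambda):=\JH\bigl(\Ind_{B(k)}^{\GL_n(k)}1\otimes\overline V_\lambda\bigr),$$
where $\JH$ denotes the set of Jordan--H\"older factors.

A character $\chi$ has \emph{exponents} $(s_j)\in\Z^J$ if $D(\chi)$ has bases with $v(A_j)=s_j$. Two characters agree on inertia if and only if their exponents differ by $(p\xi_{j-1}-\xi_j)_j$ for some integers $\xi_j$. For $\mu\in X^J$, we call $\rb$ \emph{ordinary of weight $\mu$} if it is upper triangular and its $r$-th diagonal character has exponents $\mu_{j,r}+(e-1)\eta_r$.

Let $\X$ be the reduced Emerton--Gee stack, whose $\bar\F_p$-points are the $n$-dimensional representations of $G$. We use two facts from \cite{EG}.
\begin{itemize}
\item The representations with a semi-stable lift of type $\lambda$ are the $\bar\F_p$-points of a closed substack (\S4.8).
\item If $\kappa$ is restricted and $\kappa+\eta$ is $2$-deep, then $\X$ has a unique irreducible component $\X(\kappa)$ with a dense open substack whose points are ordinary of weight $\kappa+\eta$ and have only one stable full flag (Theorem 6.5.1).\footnote{The labelling in \cite{EG} differs from ours by a duality and a twist.}
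\end{itemize}

\subsection{The main theorem}

\begin{theorem}\label{main}
There is an integer $\delta$, depending only on $n$ and $e$, such that the following statements hold for every regular Hodge type $\lambda$.
\begin{enumerate}
\item A $\delta$-generic representation $\rb:G\to\GL_n(\bar\F_p)$ has a semi-stable lift of Hodge type $\lambda$ if and only if it has a Kisin module of type $\le\lambda$.
\item Let $\kappa$ be restricted, with $\kappa+\eta$ $\delta$-deep. Every point of $\X(\kappa)$ has a semi-stable lift of Hodge type $\lambda$ if and only if $F(\kappa)\in\JH(\lambda)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Suppose that a $\delta$-generic $\rb$ has a semi-stable lift of some type $\lambda'$, regular or not. Then it has one of every regular type $\lambda$ with $\lambda'_j\le\lambda_j$ for all $j$. In particular, among regular types only the sums $\lambda_j$ matter.
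\item Regularity is needed. Take $K=\Q_p$, $n=3$, $\kappa$ as in (2), and an irregular $\lambda\ge\kappa+\eta$. Every point of $\X(\kappa)$ has a lift of type $\kappa+\eta$, hence a Kisin module of type $\le\lambda$. But $\X(\kappa)$ has dimension $3$, while the locus with lifts of type $\lambda$ has dimension $2$ (\cite{EG}, Theorem 4.8.14).
\end{enumerate}
\end{remark}

\section{The Proof of the Main Theorem}

In this section $O(1)$ denotes a number or vector bounded in terms of $n$ and $e$ alone, and $O(p)=p\cdot O(1)$. The words \emph{deep} and \emph{generic} mean $(\delta-O(1))$-deep and $(\delta-O(1))$-generic. Only finitely many such bounds occur, and we take $\delta$ large compared with all of them. Since a $d$-deep vector exists only if $p\ge2d$, the prime $p$ is large as well.

\subsection{Galois actions determined by norms}
A basis $\be$ of an $\F(\!(u)\!)$-vector space and a vector $z\in\R^n$ define an additive norm
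$$\Bigl\|\sum c_r\be_r\Bigr\|=\min_r\,(v(c_r)+z_r).$$
We say that $\be$ is \emph{orthogonal with values $z$}. For a matrix $Y$ put
$$v_z(Y)=\min_{r,s}\,(v(Y_{rs})+z_r-z_s).$$
Write $\partial=u\frac d{du}$. A \emph{frame} of $D$ is a collection $(\be_j,z_j)_{j\in J}$.

\begin{definition}\label{good}
A frame is \emph{good} if, for some $d=\delta-O(1)$ and $h=O(1)$ and all $j$:
\begin{enumerate}
\item $pz_j$ is $d$-deep;
\item the entries of $u^{z_j}A_ju^{-pz_{j-1}}$ and of its inverse have valuation $\ge-h$;
\item $v_{z_j}\bigl(\partial(A_j)A_j^{-1}\bigr)>-e$.
\end{enumerate}
\end{definition}

Condition (3) is a form of the mod $p$ monodromy condition of \cite{MLM} and \cite{Extr}. The next lemma uses the contraction argument by which canonical Galois actions are constructed in \cite{CL} and \cite{EG}, \S4.5. Given a $G$-structure, write $g(\be_j)=\be_jX_{g,j}$.

\begin{lemma}\label{action}
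A module with a good frame has a unique $G$-structure such that $v_{z_j}(X_{g,j}-1)>2h/(p-1)$ for all $g$ and $j$. It satisfies $v_{z_j}(X_{g,j}-1)\ge d/p$.
\end{lemma}

\begin{proof}
We drop the indices $j$. By (1) and (3) we have $v_z(\partial(A)A^{-1})\ge-(e-d/p)$. Induction gives $v_z(\partial^i(A)A^{-1})\ge-i(e-d/p)$. For $g\in G$ we have $g(u)=(1+t)u$ with $v(t)\ge ep/(p-1)$, and
$$g(A)A^{-1}=\sum_{i\ge0}t^i\binom{\partial}{i}(A)\,A^{-1},$$
where $\binom\partial i$ multiplies $u^l$ by $\binom li$. The terms with $0<i<p$ have $v_z\ge d/p$ by the estimate above. The terms with $i\ge p$ have $v_z\ge ie-2h\geq1$ by (2). Thus $v_z(g(A)A^{-1}-1)\ge d/p$.

An operator with matrix $X_g$ commutes with $\varphi$ exactly when
$$X_g=\bigl(A\varphi(X_g)A^{-1}\bigr)\bigl(A\,g(A)^{-1}\bigr).$$
By (2) we have $v_z(A\varphi(Y)A^{-1})\ge p\,v_z(Y)-2h$. So there is at most one solution with $v_z(X_g-1)>2h/(p-1)$. As $d/p>2h/(p-1)$, iteration starting from $1$ converges, uniformly in $g$, to a solution with $v_z(X_g-1)\ge d/p$. It is therefore continuous in $g$. Uniqueness gives $X_{gg'}=X_g\,g(X_{g'})$, and $X_g=1$ for $g\in G_\infty$.
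\end{proof}

We call this $G$-structure \emph{canonical}.

\begin{remark}\label{family}
The same proof applies to matrices $A_j\in\GL_n(S(\!(u)\!))$, where $S$ is a reduced $\F$-algebra of finite type, using the Gauss valuation on $\Fr R\,\widehat\otimes\,S$. The result is an \'etale $(\varphi,G)$-module with coefficients in $S$. These are equivalent to \'etale $(\varphi,\Gamma)$-modules (\cite{EG}, Proposition 2.7.8). After dualizing, we obtain a morphism $\Spec S\to\X$ which sends each point to the representation given by its canonical $G$-structure.
\end{remark}

\begin{lemma}\label{change}
Each of the following operations takes a good frame to a good frame with the same canonical $G$-structure:
\begin{enumerate}
\item passing to other orthogonal bases of the same norms;
\item keeping the bases and changing each $z_j$ by $O(1)/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three conditions of Definition \ref{good} depend only on the norms. Indeed, the values of an orthogonal basis are determined modulo $\Z$, up to order. The second condition says that the norm on $D_j$ differs by at most $h$ from the norm defined by $(\varphi(\be_{j-1}),pz_{j-1})$, and the latter depends only on the norm on $D_{j-1}$. The third says that $\|\nabla x\|>\|x\|-e$ for $x\ne0$, where $\nabla$ is the derivation of $D_j$ over $\partial$ which kills $\varphi(D_{j-1})$.

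If $\be P$ is another orthogonal basis, with values $z'$, then $X_g$ is replaced by $(P^{-1}X_gP)(P^{-1}g(P))$, and $v_{z'}(P^{-1}g(P)-1)\ge v(t)>1$. This proves (1).

In (2), the function $v_z$ changes by $O(1)/p$. So the bounds $-e+d/p$ and $d/p$ found above survive with $d-O(1)$ in place of $d$, while $h$ increases by $O(1)$. Now apply the uniqueness in Lemma \ref{action}.
\end{proof}

\subsection{Generic representations have good frames}

\begin{prop}\label{exist}
If $\rb$ is generic, then $D(\rb)$ has a good frame whose canonical $G$-structure is the one defined by $\rb$.
\end{prop}

\begin{proof}
The irreducible constituents of $\rb$ are induced from characters of unramified extensions. So $D(\rb^{\rm ss})$ has Frobenius matrices $A_j^0$ which are block diagonal, with one block for each constituent, and monomial, with nonzero entries in $\F^\times u^{\Z}$. There are unique $z_j\in\Z_{(p)}^n$ such that the matrices $u^{z_j}A_j^0u^{-pz_{j-1}}$ are constant. For any fundamental character $\omega_m$ belonging to an embedding which extends $\sigma_j$, the inertial characters of $\rb^{\rm ss}$ are then the $\omega_m^{(p^m-1)z_{j,r}}$. Hence
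\begin{equation}\label{gen}
\rb\text{ is $d$-generic}\iff\text{every }pz_j\text{ is $d$-deep}.
\end{equation}

We show, by induction on the number $t$ of blocks, that there is a frame as required with these $z_j$ and with $A_j=U_jA_j^0$. Here $U_j$ is block upper unipotent, and its block in position $(a,a')$, $a<a'$, has $v_z>-(a'-a)e$. Such a frame satisfies Definition \ref{good}(2) with $h=ne$.

Put $\Theta=\partial(A^0)(A^0)^{-1}$, a constant diagonal matrix, and $\tilde\partial Y=\partial Y+Y\Theta-\Theta Y$. Then
$$\partial(A)A^{-1}=\Theta+\tilde\partial(U)U^{-1}.$$
The operator $\tilde\partial$ multiplies an off-diagonal monomial matrix entry by its valuation $v_z\in\Z_{(p)}$, taken modulo $p$. If that valuation is divisible by $p$, then it lies in $p\Z+\langle pz_{j-1},\alpha\rangle$ for some root $\alpha$, so its absolute value is at least $d$. Thus $\tilde\partial$ is invertible on off-diagonal monomials with valuation in $(-ne,0)$.

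If $t=1$, take $U=1$. Both $G$-structures define irreducible, hence tame, representations. They coincide because $G_\infty$ surjects onto the tame quotient of $G$.

Let $t>1$, and write $0\to\rb''\to\rb\to\rb'\to0$ with $\rb''$ irreducible. Let $n'$ and $n''$ be the dimensions. Let $U'$ be the matrix already found for $\rb'$, and put $N'=\tilde\partial(U')U'^{-1}$. Then $N'$ is strictly block upper triangular and $v_z(N')>-e$. Consider
$$U=\begin{pmatrix}U'&Y\\0&1\end{pmatrix}.$$
Definition \ref{good}(3) holds if and only if $v_z(\tilde\partial Y-N'Y)>-e$.

Let $Z=(Z_j)$ be a collection of $n'\times n''$ matrices whose monomials all have $v_z\in(-e,0)$. There are $|\F|^{efn'n''}$ choices of $Z$. Let $(\ )_-$ denote the sum of the monomials with $v_z<0$. The equation
$$\tilde\partial Y=(N'Y)_-+Z$$
can be solved one block row at a time, from the bottom up. It has a unique solution whose monomials in the $a$-th block row have $v_z\in(-(t-a)e,0)$. The resulting frame is good. Its canonical $G$-structure is block triangular, with the canonical structures on the diagonal, because the iteration in Lemma \ref{action} preserves this shape. So each $Z$ gives a class in $\Ext^1_G(\rb',\rb'')$.

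These classes are distinct, even as extensions of $\varphi$-modules. Suppose that $Y_1$ and $Y_2$ give the same extension. Then
$$Y_1-Y_2=U'\psi(C)-C$$
for some $C=(C_j)$, where $\psi(C)_j$ is the conjugate of $\varphi(C_{j-1})$ by $A_j^0$. The map $\psi$ preserves block rows and multiplies valuations by $p$. If $C\ne0$, consider its lowest nonzero block row, and let $c$ be the valuation of that row, minimized over $j$. Then $|c|\ge d/p$. The same row of $Y_1-Y_2$ has valuation $c$ if $c>0$, and $pc\le-d$ if $c<0$. Neither lies in $(-ne,0)$. Hence $C=0$ and $Y_1=Y_2$.

By genericity, no ratio of an inertial character of $\rb''$ to one of $\rb'^{\,\rm ss}$ is trivial or cyclotomic. Local duality and the Euler characteristic formula show that $\Ext^1_G(\rb',\rb'')$ has $|\F|^{efn'n''}$ elements. So the class of $\rb$ arises from some $Z$.
\end{proof}

\subsection{From a Kisin module to a Serre weight}
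The components of the complement of the hyperplanes $\langle x,\alpha\rangle\in p\Z$ are the \emph{$p$-alcoves}. Let $\uparrow$ be the order on their union generated as follows: $x\uparrow x'$ if $x'$ is the reflection of $x$ in one of these hyperplanes and $x'-x$ is a positive multiple of a positive root. We have $x-p\alpha\uparrow x$ for $\alpha>0$, and $wx\uparrow x$ for dominant $x$ and $w\in W$. If $x\uparrow x'$ and we move $x$ inside its alcove, the relation persists when $x'$ is moved correspondingly.

For $\mu\in X^J$, consider the following condition.
\begin{equation}\label{star}
\begin{gathered}
\text{There are $\gamma,b\in X^J$, with $\gamma$ dominant, such that for all $j$}\\
\mu_j+pb_{j-1}\uparrow\gamma_j\qquad\text{and}\qquad\gamma_j-b_j-\eta\le\lambda_j-e\eta .
\end{gathered}
\end{equation}

\begin{prop}\label{normal}
Let $\rb$ be generic, with a Kisin module $\M$ of type $\le\lambda$. There is a deep $\mu\in X^J$ satisfying \eqref{star}, with $\mu=O(p)$ and $\mu-\eta$ restricted, such that $\rb$ is given by the canonical $G$-structure of a good frame with values $\mu_{j+1}/p$ and matrices
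\begin{equation}\label{form}
A_j=u^{(e-1)\eta}P_j\,u^{\mu_j},\qquad P_j\in\GL_n(\F[\![u]\!]).
\end{equation}
\end{prop}

\begin{proof}
Give the $D_j$ the norms of Proposition \ref{exist}. Choose a basis $\be_j$ of $\M_j$ which is orthogonal for the norm, and order it so that its values $z_j$ are dominant.

\emph{Step 1: the weight.} Fix $j$ and put $\bar\be=\varphi(\be_{j-1})$. Let $D^r\subset D_j$ be the span of $\bar\be_r,\dots,\bar\be_n$. Choose an orthogonal basis $\bff_j$ with $\bff_{j,r}\in\bar\be_r+D^{r+1}$, and let $\zeta_j$ be its values. Thus $\bar\be=\bff_jU$ with $U$ lower unipotent, and $\zeta_{j,r}$ is the quotient norm of $\bar\be_r$ in $D^r/D^{r+1}$. By Definition \ref{good}(2),
$$\zeta_j=pz_{j-1}+O(1).$$
Define $\beta_j\in X$ by requiring that $u^{-\beta_{j,r}}\bar\be_r$ generate the image of $\M_j\cap D^r$ in $D^r/D^{r+1}$. In a basis of $\M_j$ adapted to the flag, the matrix of $\bar\be$ is triangular with diagonal $u^{\beta_j}$. Comparing minors gives $\beta_j\le\lambda_j$. By Lemma \ref{fold} below,
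\begin{equation}\label{up}
p(\zeta_j-\beta_j)\uparrow pz_j .
\end{equation}
In particular $\zeta_j=\tilde w_j(z_j)$ for a unique $\tilde w_j\in X\rtimes W$.

Let $\theta_j\in X$ be determined by $0\le\zeta_{j,n}-\theta_{j,n}<1$ and $0<\langle\zeta_j-\theta_j,\alpha\rangle<1$ for all simple $\alpha$. Put
$$\gamma_j=\theta_j-(e-1)\eta,\qquad b_j=\theta_j-\beta_j,$$
$$y_j=\gamma_{j+1}/p,\qquad\mu_{j+1}=p\bigl(\tilde w_j(y_j)-\theta_j\bigr).$$
Then $\gamma_{j+1}=pz_j+O(1)$. So $\gamma_{j+1}$ lies in the $p$-alcove of $pz_j$, and it is dominant and deep. Similarly $\mu_{j+1}=p(\zeta_j-\theta_j)+O(1)$. So $\mu\in X^J$ is deep, $\mu=O(p)$, and $\mu-\eta$ is restricted. Moving $pz_j$ to $py_j$ in \eqref{up} gives $\mu_{j+1}+pb_j\uparrow\gamma_{j+1}$. Finally $\gamma_j-b_j-\eta=\beta_j-e\eta$. This proves \eqref{star}.

\emph{Step 2: the frame.} Put $\bff_j'=\bff_ju^{-\theta_j}$. By Lemma \ref{change}, the frame $(\bff'_j,\mu_{j+1}/p)$ is good and its canonical $G$-structure is that of $\rb$.

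This frame defines the same norms as $(\be_j,y_j)$. Indeed, the assertion that $(\be_j,x)$ and $(\bff_j,\tilde w_jx)$ define the same norm is a set of inequalities between integers and differences of coordinates of $x$. It holds for $x=z_j$, hence for $x=y_j$.

Applying $\varphi$, we find that $\varphi(\bff'_{j-1})u^{-\mu_j}$ and $\bar\be\,u^{-\gamma_j}$ are orthogonal bases with values $0$ for one and the same norm. So they differ by some $P'\in\GL_n(\F[\![u]\!])$. With $U'=u^{\theta_j}Uu^{-\theta_j}$ this reads
$$\varphi(\bff'_{j-1})=\bff'_j\,U'u^{(e-1)\eta}P'u^{\mu_j}.$$
To obtain \eqref{form}, it suffices to show that $u^{-(e-1)\eta}U'u^{(e-1)\eta}$ is integral, that is,
\begin{equation}\label{pole}
v(U'_{sr})\ge-(s-r)(e-1)\qquad(s>r).
\end{equation}

Regard $\theta=\theta_j$ also as a diagonal matrix. The derivation $\nabla$ kills $\bar\be=\bff_j'U'u^{\theta}$. So its matrix in the basis $\bff_j'$ is $-(\theta+N)$, where $N$ is strictly lower triangular and
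$$\partial U'+U'\theta-\theta U'=NU'.$$
Since $\mu_{j+1}$ is dominant, Definition \ref{good}(3) shows that the entries of $N$ have valuation $\ge1-e$. By induction on $s-r$, the $(s,r)$ entry of $NU'$ satisfies the bound in \eqref{pole}. On the left side, the coefficient of $u^i$ in $U'_{sr}$ is multiplied by $i+\theta_r-\theta_s$. Definition \ref{good}(2) gives $\|\bar\be_r\|\ge\theta_r-O(1)$, so $v(U'_{sr})\ge-O(1)$. As $\theta$ is deep, the multiplier is nonzero modulo $p$ for every negative $i$ which can occur. This proves \eqref{pole}.
\end{proof}

\begin{lemma}\label{fold}
Let $\be$ be a basis of a lattice in an $\F(\!(u)\!)$-vector space with a full flag. Choose generators of the lattices induced on the graded pieces. For $x\in\R^n$, let $\phi(x)\in\R^n$ list their values under the quotient norms induced by $(\be,x)$. If $z$ is dominant and $pz$ lies in a $p$-alcove, then $p\phi(z)\uparrow pz$.
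\end{lemma}

\begin{proof}
Rescale so that the hyperplanes are $\langle x,\alpha\rangle\in\Z$. The map $\phi$ is the restriction to an apartment of the Bruhat--Tits retraction defined by the flag. It fixes $0$, and on each closed alcove it agrees with an element of the affine Weyl group. After composing with an element of $W$, it fixes the dominant alcove $C_0$ at $0$. It then takes a minimal gallery from $C_0$ to $z$ to a possibly stuttering gallery of the same type. So, up to $W$, the point $\phi(z)$ lies below $z$ in the Bruhat order. It is therefore obtained from $z$ by elements of $W$ and by reflections in hyperplanes which separate the current point from $0$.

The set $\Sigma=\{x:wx\uparrow z\text{ for all }w\in W\}$ contains $z$ and is $W$-stable. It remains to see that it is stable under these reflections. Let $x\in\Sigma$, let $\langle x,\alpha\rangle>i>0$ for a root $\alpha$ and an integer $i$, and put $x'=s_\alpha x+i\alpha$. If $w\alpha>0$, then $wx'\uparrow wx$. If $w\alpha<0$, then $wx'\uparrow ws_\alpha x$. Hence $x'\in\Sigma$.
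\end{proof}

\begin{remark}
The construction of $\mu$ is modelled on the extremal weights of \cite{Extr}. The Kisin module selects a Weyl chamber, and \eqref{star} records how its type bounds the weight, however far the module is from the norm.
\end{remark}

\subsection{Deformation to an ordinary representation}

\begin{prop}\label{deform}
Let $\rb$ and $\mu$ be as in Proposition \ref{normal}. There is an irreducible variety $\Y$ and a morphism $\Y\to\X$ whose image contains $\rb$, such that the points of a dense open subset of $\Y$ are ordinary of weight $\mu$.
\end{prop}

\begin{proof}
We vary the $P_j$ in \eqref{form} and keep the values $\mu_{j+1}/p$. Conditions (1) and (2) of Definition \ref{good} always hold. Fix $j$, regard $\mu_j$ as a diagonal matrix, and put
$$\Delta(P)=\partial(P)P^{-1}+P\mu_jP^{-1}.$$
Condition (3) says that
\begin{equation}\label{hess}
v(\Delta(P_j)_{sr})>(e-1)(s-r)+\frac{\mu_{j+1,r}-\mu_{j+1,s}}p-e\qquad(s>r).
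\end{equation}
The right side is $O(1)$. It increases with the interval $[r,s]$, and it is negative for $s=r+1$. So \eqref{hess} defines a closed subscheme $\Y_j$ of the algebraic group $\GL_n(\bar\F_p[u]/u^c)$, for some positive $c=O(1)$.

We claim that $\Y_j$ is smooth and connected.\footnote{For $e=1$ this is close to the corresponding fact for regular semisimple Hessenberg varieties.} It is stable under left multiplication by $B$, right multiplication by $T$, and scaling of $u$. The closure of every orbit contains a permutation matrix. To see this, first contract $P$ to $P(0)$. Then write $P(0)\in Bw\,U$ with $w\in W$ and $U$ a lower unipotent matrix, and contract $U$ to $1$ using the torus.

At $w$, the differential of $\Delta$ is $Y\mapsto\partial Y+[Y,w\mu_jw^{-1}]$. It is bijective on off-diagonal matrices modulo $u^c$, because $\mu_j$ is deep. So $\Y_j$ is smooth at each $w$. The singular locus is closed and invariant, hence empty.

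For a simple root $\alpha$, let $L_\alpha$ be the corresponding Levi subgroup. Then $L_\alpha w\subset\Y_j$, since \eqref{hess} imposes nothing when $s=r+1$. This joins $w$ to $s_\alpha w$, and the claim follows.

Let $\Y=\prod_j\Y_j$. Lift the universal matrices to power series by keeping the coefficients of $u^i$, $i\ge c$, equal to those belonging to $\rb$. Remark \ref{family} gives a morphism $\Y\to\X$ through $\rb$. Consider the open set where all lower right principal minors of the $P_j(0)$ are nonzero. It contains the identity, so it is dense.

It remains to treat matrices $A_j=u^{\nu}P_ju^{\mu_j}$ with $\nu$ dominant, $\mu_j$ strictly dominant and these minors nonzero. The matrix $u^{-\nu_n-\mu_{j,n}}A_j$ is integral. Modulo $u$, only its last column is nonzero, and the last entry of that column is nonzero. Successive approximation gives a $\varphi$-stable line with exponents $\nu_n+\mu_{j,n}$. Its $j$-th component is spanned by a vector with coordinates $u^{\nu_r-\nu_n}x_r$, where $x_n=1$ and $x_r\equiv(P_j)_{rn}/(P_j)_{nn}$ modulo $u$.

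The quotient has matrices of the same form, with $P_j(0)$ replaced by the Schur complement of its last entry. By induction, $D$ has a filtration with exponents $\nu_r+\mu_{j,r}$, in which $r=n$ is the submodule. Since $D(\ )$ is contravariant and $\nu=(e-1)\eta$, the representation is ordinary of weight $\mu$.
\end{proof}

Choose one embedding $\tau_j$ above each $\sigma_j$. Let $\tilde\mu$ be the Hodge type which equals $\mu_j$ at $\tau_j$ and $\eta$ at the other embeddings.

\begin{lemma}\label{ordinary}
Let $\mu$ be deep, with $\mu-\eta$ restricted. A representation which is ordinary of weight $\mu$ is generic, and it has an upper triangular crystalline lift of Hodge type $\tilde\mu$.
\end{lemma}

\begin{proof}
The vectors $z_j$ in \eqref{gen} satisfy $pz_{j-1}=\mu_j+(e-1)\eta+z_j$. So $\langle z_j,\alpha\rangle=O(1)$ for all roots $\alpha$, and $pz_{j-1}$ is deep. This proves genericity. In particular no ratio of two diagonal characters is cyclotomic.

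The $r$-th diagonal character lifts to a crystalline character with Hodge--Tate weights $\tilde\mu_{\tau,r}$. We lift the extension classes one after another. Each lift is sought in $H^1(G,M)$, where $M$ is a lattice in a crystalline representation with strictly positive Hodge--Tate weights. By local duality $H^2(G,M)=0$, so the class does lift. The Bloch--Kato dimension formula gives $H^1_f(G,M[1/p])=H^1(G,M[1/p])$, so the lift is crystalline.
\end{proof}

\subsection{The connection to Jordan--H\"older factors}
Put $\Lambda_j=\lambda_j-e\eta$. It is dominant because $\lambda$ is regular. For $\nu\in X^J$, let $I(\nu)$ be the representation of $\GL_n(k)$ induced from the character $\nu$ of $B(k)$. By the projection formula,
\begin{equation}\label{union}
\JH(\lambda)=\bigcup_\nu\JH(I(\nu)),
\end{equation}
where $\nu$ runs over the elements with $w\nu_j\le\Lambda_j$ for all $j$ and all $w\in W$.

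\begin{prop}\label{JH}
Let $\kappa$ be restricted and $\mu=\kappa+\eta$ deep. Then $F(\kappa)\in\JH(\lambda)$ if and only if $\mu$ satisfies \eqref{star}. In that case $\JH(\overline V_{\tilde\mu})\subset\JH(\lambda)$.
\end{prop}

We need some standard facts, for which we refer to \cite{Jan}, II.6--11. Write $(\iota\xi)_j=\xi_{j-1}$, so that $L(p\iota\xi)$ and $L(\xi)$ have the same restriction to $\GL_n(k)$. Let $\alpha_0$ be the highest root. If $\sigma$ is restricted, $\sigma+\eta$ is deep, and $\xi$ is dominant with all $\langle\xi_j,\alpha_0\rangle<n$, then the translation principle gives
\begin{equation}\label{translate}
\ch\bigl(L(\sigma)\otimes L(\xi)\bigr)=\sum_\epsilon\ch L(\sigma+\epsilon).
\end{equation}
Here $\epsilon$ runs over the weights of $L(\xi)$, with multiplicity, and each $\sigma+\epsilon$ is restricted.

For the product of the first Frobenius kernel with the torus, let $\hZ(\nu)$ and $\hL(\nu)$ be the baby Verma module and the simple module of highest weight $\nu$. Let $\hQ(\nu)$ be the projective cover of $\hL(\nu)$. For restricted $\kappa$, reciprocity gives $\ch\hQ(\kappa)=q_\kappa\cdot\ch L((p-1)\eta)$, where
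$$q_\kappa=\sum_\nu[\hZ(\nu):\hL(\kappa)]\,\mathrm e^{\nu-(p-1)\eta},$$
and $q_\kappa$ is $W^J$-invariant. The next lemma is a form of Jantzen's generic decomposition pattern \cite{Jan81}.

\begin{lemma}\label{decomp}
If $\kappa$ is restricted and $\kappa+\eta$ is deep, then for every $\nu\in X^J$
$$[I(\nu):F(\kappa)]=\sum_{b\in X^J}[\hZ(\nu+b):\hL(\kappa+p\iota b)].$$
\end{lemma}

\begin{proof}
We use the formula of Chastkofsky and Jantzen (\cite{Cha}, \cite{Jan81}; see the appendix of \cite{Her} for reductive groups). It says that the Brauer character of $\GL_n(k)$ defined by $\ch\hQ(\kappa)$ is projective, and contains the projective cover of $F(\sigma)$ with multiplicity
$$\sum_{\xi\text{ dominant}}[L(\sigma)\otimes L(\xi):L(\kappa+p\iota\xi)].$$
Suppose that a term is nonzero. Pairing $\kappa+p\iota\xi\le\sigma+\xi$ with $\alpha_0$ gives $\langle\xi_j,\alpha_0\rangle<n$ for all $j$. By the linkage principle $\sigma+\eta$ is deep. By \eqref{translate}, the weight $\kappa+p\iota\xi$ is then restricted. So $\xi$ is central and $F(\sigma)=F(\kappa)$.

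Thus the projective cover of $F(\kappa)$ has character $q_\kappa\cdot\mathrm{St}$. The Steinberg representation restricts to $\Ind_{T(k)}^{B(k)}1$ on $B(k)$. Hence $[I(\nu):F(\kappa)]$ is the multiplicity of $\nu|_{T(k)}$ in $q_\kappa$. The weights which are trivial on $T(k)$ form the lattice $(p\iota-1)X^J$, and this contains $(p-1)\eta$. The formula follows.
\end{proof}

The following weak converse of strong linkage will be enough for us. See \cite{DS} for a precise result.

\begin{lemma}\label{verma}
Let $x,\gamma\in X$ with $x\uparrow\gamma$. Then $\hL(x-\eta+p\xi)$ is a composition factor of $\hZ(\gamma-\eta)$ for some $\xi\ge0$.
\end{lemma}

\begin{proof}
Let $M(\gamma)$ be the $X$-graded Verma module of highest weight $\gamma-\eta$ for the enveloping algebra of $\mathfrak{gl}_n(\F)$. Suppose first that $x=\gamma-i\alpha$, with $\alpha>0$, $i>0$ and $i\equiv\langle\gamma,\alpha\rangle$ modulo $p$. Choose $\gamma'\in\gamma+pX$ with $\langle\gamma',\alpha\rangle=i$. Over $\Q$, the Verma module of highest weight $\gamma'-\eta$ has a singular vector of weight $\gamma'-\eta-i\alpha$. Scale it to be primitive in $U(\mathfrak n^-_{\Z})$ and reduce modulo $p$. We get a nonzero map $M(x)\to M(\gamma)$, which is injective because $U(\mathfrak n^-_\F)$ is a domain.

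Composing such maps, we see that $\hL(x-\eta)$ is a subquotient of $M(\gamma)$ whenever $x\uparrow\gamma$. The $p$-th powers of the negative root vectors filter $M(\gamma)$ by modules $\hZ(\gamma-\eta-p\xi)$ with $\xi\ge0$, and the filtration is finite on each weight space. This gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{JH}]
Assume \eqref{star}. By Lemma \ref{verma} we may increase the $b_j$ so that
\begin{equation}\label{baby}
[\hZ(\gamma-\eta):\hL(\kappa+p\iota b)]\ne0,\qquad\gamma\text{ is dominant},\qquad\nu:=\gamma-b-\eta\le\Lambda .
\end{equation}
The first condition implies that $\gamma$ is deep, and that $\langle\gamma_{j+1},\alpha\rangle=p\langle b_j,\alpha\rangle+O(p)$ for all roots $\alpha$. Among the pairs satisfying \eqref{baby}, choose one which minimizes $\sum_j\sum_{\alpha>0}\langle\gamma_j,\alpha\rangle$. We claim that $\nu$ is dominant.

Suppose that $\langle\nu_j,\alpha\rangle<0$ for a simple root $\alpha$. Then $\langle b_j,\alpha\rangle\ge\langle\gamma_j,\alpha\rangle\ge\delta-O(1)$, so $\langle\gamma_{j+1},\alpha\rangle>2p$. Replace $b_j$ by $b_j-\alpha$ and $\gamma_{j+1}$ by $\gamma_{j+1}-p\alpha$. The first two conditions in \eqref{baby} are preserved. As $\langle\Lambda_j-\nu_j,\alpha\rangle>0$, the coefficient of $\alpha$ in $\Lambda_j-\nu_j$ is positive. So $\nu_j+\alpha\le\Lambda_j$, and the third condition is preserved too. This contradicts minimality. Now $F(\kappa)\in\JH(\lambda)$ by Lemma \ref{decomp} and \eqref{union}.

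Conversely, let $F(\kappa)\in\JH(\lambda)$. There are $\nu$ as in \eqref{union} and $b\in X^J$ such that $\gamma-p\iota(b+\eta)$ is a weight of $q_\kappa$, where $\gamma=\nu+b+\eta$. Choose $w_j\in W$ with $\gamma_j'=w_j\gamma_j$ dominant, and put $b_j'=w_j(b_j+\eta)-\eta$. By the invariance of $q_\kappa$, the module $\hL(\kappa_j+pb'_{j-1})$ occurs in $\hZ(w_{j-1}\gamma_j-\eta)$. Strong linkage gives
$$\mu_j+pb'_{j-1}\uparrow w_{j-1}\gamma_j\uparrow\gamma'_j .$$
Also $\gamma_j'-b_j'-\eta=w_j\nu_j\le\Lambda_j$. So \eqref{star} holds.

For the last assertion, let $(\gamma,b)$ be as in \eqref{star}. The representation $\overline V_{\tilde\mu}$ has the character of the Weyl module of highest weight $\kappa$. Write a composition factor of that module as $L(\sigma+p\iota\xi)$, with $\sigma$ restricted and $\xi$ dominant. Then $\sigma_j+\eta+p\xi_{j-1}\uparrow\mu_j$. So $\sigma+\eta$ is deep and $\langle\xi_j,\alpha_0\rangle<n$. By Steinberg's tensor product theorem and \eqref{translate}, the factors of its restriction to $\GL_n(k)$ are the $F(\sigma+\epsilon)$, with $\epsilon$ a weight of $L(\xi)$.

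Now $\sigma_j+\eta+p(\xi_{j-1}+b_{j-1})\uparrow\gamma_j$. Moving inside the alcoves, we get
$$\sigma_j+\epsilon_j+\eta+p(\xi_{j-1}+b_{j-1})\uparrow\gamma_j+w_j\epsilon_j$$
for some $w_j\in W$, and the right side is dominant. Since $w_j\epsilon_j\le\xi_j$, the deep weight $\sigma+\epsilon+\eta$ satisfies \eqref{star}. By the first part, $F(\sigma+\epsilon)\in\JH(\lambda)$.
\end{proof}

\subsection{The existence of semi-stable lifts}
The one global step is the familiar change of weight on a definite unitary group, used for instance in \cite{GG} and \cite{EG14}.

\begin{lemma}\label{global}
Let $p>2n+2$. Suppose that $\rb$ has an upper triangular crystalline lift of regular Hodge type $\lambda'$, and that $\JH(\overline V_{\lambda'})\subset\JH(\lambda)$. Then $\rb$ has a semi-stable lift of Hodge type $\lambda$.
\end{lemma}

\begin{proof}
The given lift is potentially diagonalizable (\cite{BLGGT}, Lemma 1.4.3). By \cite{EG14}, Corollary A.7 and \cite{BLGGT}, Theorem 4.4.1 (see also \cite{six}, \S2), there are the following objects:
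\begin{itemize}
\item a CM field $L$ such that each place $v\mid p$ of $L^+$ splits in $L$ and has $L_v^+\simeq K$;
\item a definite unitary group of rank $n$ over $L^+$, split at these places;
\item an absolutely irreducible mod $p$ representation $\bar r$ of $\gal(\bar L/L)$, which restricts to $\rb$ at a chosen place above each $v$, and which is automorphic for this group, of level prime to $p$ and of Hodge type $\lambda'$ at each chosen place.
\end{itemize}

Fix a sufficiently small level away from $p$. For a module $\Sigma$ over $\prod_{v\mid p}\GL_n(\O_K)$, let $S(\Sigma)$ be the space of algebraic automorphic forms with coefficients in $\Sigma$, localized at the maximal ideal of $\bar r$. The functor $S$ is exact, and it is nonzero on a lattice in $\bigotimes_vV_{\lambda'}$.\footnote{Other normalizations replace all coefficient modules by their duals and twist them by one fixed character. This does not affect inclusions between sets of Jordan--H\"older factors.} So it is nonzero on some $\bigotimes_v F_v$ with all $F_v\in\JH(\overline V_{\lambda'})$. By hypothesis it is then nonzero on a lattice in $\bigotimes_v(\Ind_{B(k)}^{\GL_n(k)}1\otimes V_\lambda)$.

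Hence $\bar r$ arises from an automorphic representation of weight $V_\lambda$ with Iwahori-fixed vectors at each $v\mid p$. By local-global compatibility \cite{LGC}, the associated Galois representation is semi-stable of Hodge type $\lambda$ at the chosen places. Since $\bar r$ is irreducible, any stable lattice reduces to $\bar r$. Its restriction to $G$ is the required lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be deep, with $\mu-\eta$ restricted, and suppose that it satisfies \eqref{star}. By Lemma \ref{ordinary}, Proposition \ref{JH} and Lemma \ref{global}, every representation which is ordinary of weight $\mu$ has a semi-stable lift of type $\lambda$.

(1) One direction is Proposition \ref{necessary}. Conversely, let $\rb$ be generic with a Kisin module of type $\le\lambda$. Take $\mu$ and $\Y$ from Propositions \ref{normal} and \ref{deform}. The points of $\Y$ with a semi-stable lift of type $\lambda$ form a closed set which contains a dense open set. So every point of $\Y$ has such a lift, and in particular $\rb$ does.

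(2) If $F(\kappa)\in\JH(\lambda)$, then $\kappa+\eta$ satisfies \eqref{star} by Proposition \ref{JH}. So a dense set of points of $\X(\kappa)$ have lifts of type $\lambda$, and therefore all points do.

Conversely, suppose that all points do. Choose a nonempty open substack $\mathcal U$ of $\X$, contained in $\X(\kappa)$, whose points are ordinary of weight $\kappa+\eta$ and have a unique stable full flag. A point $\rb$ of $\mathcal U$ is generic by Lemma \ref{ordinary}, and it has a Kisin module of type $\le\lambda$. Let $\mu$ and $\Y$ be attached to it as above. Then $F(\mu-\eta)\in\JH(\lambda)$.

As $\Y$ is irreducible, some point of $\mathcal U$ is also ordinary of weight $\mu$. The uniqueness of its flag gives $\mu-\eta-\kappa=(p\iota-1)\xi$ with $\xi\in X^J$. The left side pairs with each simple root to a number of absolute value less than $p-1$. This forces $\xi$ to be central. Hence $F(\kappa)=F(\mu-\eta)$ lies in $\JH(\lambda)$.
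\end{proof}

We close by showing that Theorem \ref{main}(1) fails without a hypothesis on $\rb$.

\begin{example}\label{example}
Let $K=\Q_p$, $p\ge5$ and $\pi=p$, and let $\omega$ be the mod $p$ cyclotomic character. Let $\rb$ be the twist by $\omega^{-1}$ of the extension of $1$ by $\omega$ given by the Kummer class of $p$. That class vanishes on $G_\infty$. So $\rb|_{G_\infty}=1\oplus\omega^{p-2}$, and $\rb$ has a Kisin module of type $\lambda=(p-2,0)$.

On the other hand $\rb$ is tr\`es ramifi\'ee, so its only Serre weight is $\mathrm{Sym}^{p-1}\otimes\det^{-1}$. By \eqref{union}, the set $\JH(\lambda)$ consists of the factors of the $I(i,p-3-i)$ with $0\le i\le p-3$. The only twist of $\mathrm{Sym}^{p-1}$ among them is $\mathrm{Sym}^{p-1}\otimes\det^{(p-3)/2}$. The Breuil--M\'ezard conjecture is known for $\rb$ \cite{Pas}, and it shows that $\rb$ has no semi-stable lift of Hodge type $\lambda$. A criterion valid for all $\rb$ must therefore involve the action of $G$, as Liu's $(\varphi,\hat G)$-modules do.
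\end{example}

\end{document}
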